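\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem*{rk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\X}{\mathsf X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

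\title{\textbf{Resolution into domain walls for the one-dimensional\\
Landau--Lifshitz--Gilbert equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove soliton resolution for the Landau--Lifshitz--Gilbert equation on the
line, with an easy axis, any positive damping and no applied field: every finite
energy solution decomposes, as time goes to infinity, into finitely many domain
walls. For a biaxial anisotropy, Bloch walls and N\'eel walls form two trains
which expand independently of each other, according to an explicit logarithmic
law. For a uniaxial anisotropy, the walls separate logarithmically and carry
phases. The relative phases converge when the damping is strong, and may wind
forever when it is weak. In both cases, every number of walls occurs. The proof
reduces the flow to first order Toda systems, with complex coefficients in the
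uniaxial case.
\end{abstract}

\noindent{\bf MSC 2020 Classification}: 35B40, 35C08, 35K59, 35Q60, 82D40

\medskip

\noindent{\bf Keywords}: Landau--Lifshitz--Gilbert equation, domain walls,
soliton resolution, first order Toda system, phase locking

\section{Introduction}

We study the large time behavior of the Landau--Lifshitz--Gilbert equation
\begin{equation}\label{llg}
\partial_t m=\alpha\,\tau(m)+\beta\, m\times\tau(m),\qquad
\tau(m)=m''-\Lambda m+\big(|m'|^2+\Lambda m\cdot m\big)m,
\end{equation}
where $m(t):x\in\R\mapsto m(t,x)\in\mathbb S^2$, the prime stands for
$\partial_x$, and
\[
\alpha>0,\qquad \beta\in\R,\qquad \Lambda=\diag(\kappa_1^2,\kappa_2^2,0),\qquad
0<\kappa_1\le\kappa_2 .
\]
This equation describes the magnetization of a ferromagnetic wire with easy axis
$e_3$. The material is \emph{uniaxial} if $\kappa_1=\kappa_2=\kappa$, and
\emph{biaxial} if $\kappa_1<\kappa_2$. The field $-\tau(m)$ is the $L^2$ gradient
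of the energy
\[
E(m)=\frac12\int_\R\big(|m'|^2+\Lambda m\cdot m\big)\,dx .
\]
Let $\cE$ be the set of maps with finite energy. Such maps tend to $e_3$ or $-e_3$
at each end of the line, and two maps with the same limits differ by an $H^1$
function. We use the corresponding $H^1$ topology. The Cauchy problem is globally
well posed in $\cE$ (see Proposition \ref{cauchy}).

\medskip

To state our results, we need the stationary solutions. In the uniaxial case,
writing $\R^3=\C\times\R$, the nonconstant ones are the translates of the
\emph{domain walls}
\begin{equation}\label{wall}
W_{\varphi,o}(x)=\big(e^{i\varphi}\sech\kappa x,\ o\tanh\kappa x\big),\qquad
\varphi\in\R,\quad o=\pm1 .
\end{equation}
In the biaxial case, put $\xi_a=\kappa_a(x-z_a)$ with $z_1,z_2\in\R$, and
$\kappa_0=(\kappa_2^2-\kappa_1^2)^{1/2}$. Up to the signs of the three
components, the nonconstant stationary solutions are the \emph{Bloch walls}
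$(\sech\xi_1,0,\tanh\xi_1)$, the \emph{N\'eel walls} $(0,\sech\xi_2,\tanh\xi_2)$,
and the \emph{Bloch--N\'eel pairs}
\begin{equation}\label{pair}
\cP(\xi_1,\xi_2)=
\frac{\big(\kappa_0\sinh\xi_2,\ \kappa_0\cosh\xi_1,\
\kappa_2\sinh\xi_1\sinh\xi_2-\kappa_1\cosh\xi_1\cosh\xi_2\big)}
{\kappa_2\cosh\xi_1\cosh\xi_2-\kappa_1\sinh\xi_1\sinh\xi_2}.
\end{equation}
Their energies are $2\kappa_1$, $2\kappa_2$ and $2\kappa_1+2\kappa_2$. A pair
consists of a Bloch wall and a N\'eel wall at rest at an arbitrary distance. These
solutions are known, see for instance Alonso-Izquierdo, Gonz\'alez Le\'on and
Mateos Guilarte \cite{AGM}. For a stationary solution $Q$, we write
$Q^\flat=Q-Q(-\infty)$.

\bigskip

Let us review the literature on the dynamics. The stability of one wall was proved
by Carbou and Labb\'e \cite{CL}, by Takasao \cite{T} for Walker's travelling wall,
and by C\^ote and Ignat \cite{CI} in the energy space, with a small time dependent
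applied field and the Dzyaloshinskii--Moriya interaction. C\^ote and Ferriere
\cite{CF} proved the stability of two distant walls which an applied field pulls
apart, so that their interaction is integrable in time. Without field, the
interaction of two walls was described formally by Ghosh, Huang and Tchernyshyov
\cite{GHT}. For the stability of one wall without damping, see Ibrahim, Melcher
and Shimizu \cite{IMS}.

All these theorems concern data close to one or two walls. C\^ote and Ignat
\cite[Section 1.4]{CI} conjectured that, at least for small applied fields, generic
solutions of the uniaxial equation behave like a combination of distant walls, and
suggested that at most two walls can survive. Ferriere \cite[Section 1.3]{F}
presents this decomposition as the soliton resolution conjecture for the
equation. We prove it in the absence of applied field, for all data, and for both
anisotropies. We start with the biaxial case, where the answer is explicit.

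\begin{mainthm}[Resolution and universal expansion law in the biaxial case]
\label{th1}
Let $\kappa_1<\kappa_2$ and let $m$ solve \eqref{llg} with data in $\cE$. There
exist integers $k_1,k_2\ge0$, a sign $\omega$ and $\eta>0$ such that, with
\[
\cV_a=\Big\{\frac1{\kappa_a}\Big(j-\frac{k_a+1}2\Big)\ :\ j=1,\dots,k_a\Big\},
\qquad a=1,2,
\]
we have
\begin{equation}\label{res1}
\Big\|m(t)-\omega e_3-\sum_{v\in\cV_1\cup\cV_2}Q_v^\flat(\cdot-v\log t)\Big\|_{H^1}
=O(t^{-\eta})\quad\mbox{as }t\to\infty .
\end{equation}
Here $Q_v$ does not depend on time. It is a Bloch wall if
$v\in\cV_1\setminus\cV_2$, a N\'eel wall if $v\in\cV_2\setminus\cV_1$, and a pair
if $v\in\cV_1\cap\cV_2$. Every value of $(k_1,k_2)$ occurs. For each $k_1$, the
data leading to $(k_1,0)$ form an open set.
\end{mainthm}

\begin{rk}
The proof also determines the relative signs and the constant terms in the
distances inside each train, see \eqref{gaps}. If $\kappa_1/\kappa_2$ is
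irrational, a pair appears only when $k_1$ and $k_2$ are both odd, and it stays
at rest.
\end{rk}

\begin{mainthm}[Resolution in the uniaxial case]\label{th2}
Let $\kappa_1=\kappa_2=\kappa$ and let $m$ solve \eqref{llg} with data in $\cE$.
There exist an integer $k\ge0$, a sign $\omega$ and real $C^1$ functions
$z_j,\varphi_j$ such that
\begin{equation}\label{res2}
\Big\|m(t)-\omega e_3-\sum_{j=1}^k
W^\flat_{\varphi_j(t),(-1)^j\omega}(\cdot-z_j(t))\Big\|_{H^1}=O(t^{-3/8})
\quad\mbox{as }t\to\infty .
\end{equation}
If $k\ge2$, then
\[
\kappa\min_{j<k}\big(z_{j+1}(t)-z_j(t)\big)=\log t+O(1),\qquad
\max_j|z_j(t)|=O(\log t).
\]
Every value of $k$ occurs.
\end{mainthm}

\begin{rk}
If $k_1,k_2\le1$ in Theorem \ref{th1}, or $k\le1$ in Theorem \ref{th2}, then $m(t)$
converges exponentially fast to a stationary solution. In all other cases,
$E(m(t))-\lim E(m)$ is comparable to $1/t$. See Proposition \ref{decay}.
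\end{rk}

\begin{rk}
The model of \cite{CI,CF} has the energy
$\frac12\int|m'|^2+2\gamma\,m'\cdot(e_3\times m)+1-m_3^2$, with $|\gamma|<1$. As
observed in \cite{CI}, multiplying $m_1+im_2$ by $e^{i\gamma x}$ removes the
middle term. This gives $E$ with $\kappa^2=1-\gamma^2$, and the change of unknown
commutes with the cross product. Our uniaxial results therefore cover that model at
zero field. We make no claim when a field is applied.
\end{rk}

In contrast with Theorem \ref{th1}, the parameters in Theorem \ref{th2} obey no
single law.

\begin{mainthm}[Locking and winding of the phases]\label{th3}
Let $\kappa_1=\kappa_2=\kappa$.\\
(i) For every $k\ge2$ there is $b_k\in(0,\infty]$, with $b_2=\infty$, such that if
$|\beta|<b_k\alpha$, every solution with $k$ walls satisfies
\[
\kappa z_j(t)+i\varphi_j(t)=\Big(j-\frac{k+1}2+i\Omega\Big)\log t+\zeta_j^\infty
+O(t^{-\eta})
\]
for some $\zeta_j^\infty\in\C$ and $\eta>0$. Here $\Omega=0$ if $k$ is odd, and
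$\Omega=\frac{\omega\beta}{2\alpha}$ if $k$ is even.\\
(ii) If $\beta\neq0$ and $\alpha/|\beta|$ is small enough, there is a solution with
five walls such that $\kappa(z_{j+1}-z_j)=\log t+O(1)$ for $j=1,\dots,4$, and
\[
|\varphi_3(t)-\varphi_2(t)|\ge\frac{|\beta|}{4\alpha}\log t\quad\mbox{for large }t.
\]
\end{mainthm}

\begin{rk}
We do not classify all the motions allowed by Theorem \ref{th2} for weak damping.
\end{rk}

Two standard tools enter the proof:\\
- compactness and modulation, which bring the solution close to a finite
dimensional family;\\
- an inequality between the energy and its dissipation, in the spirit of
\L ojasiewicz, Simon, and Otto and Reznikoff \cite{OR}, which makes the error terms
integrable in time.

Two further difficulties are specific to \eqref{llg}. First, a Bloch wall and a
N\'eel wall need not separate, and may cross each other. We build one family of
approximate solutions which is valid for all their relative positions. Using the
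first integrals of the stationary equation, we then show that the force between two
walls of one kind is transmitted unchanged through the walls of the other kind.
Second, in the uniaxial case, neighboring walls have opposite gyrotropic signs.
The reduced system is then not a gradient flow, which is the source of item (ii) of
Theorem \ref{th3}.

\bigskip

The reduction of front dynamics to exponentially interacting particles goes back at
least to Carr and Pego \cite{CP}. For semilinear gradient systems, see Bethuel,
Orlandi and Smets \cite{BOS} for slow motion, and Risler \cite{R} for relaxation to
terraces of stationary solutions. First order Toda systems also govern
characteristic blow-up points of semilinear waves (Merle and Zaag \cite{MZ}) and
soliton resolution for the damped Klein--Gordon equation (C\^ote, Martel and Yuan
\cite{CMY}). Azaiez, Jendrej and Zaag \cite{AJZ} proved phase locking for a gradient
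Toda system with phases, by means of a rescaled interaction energy and of the
discrete Dirichlet Laplacian (see also Jendrej and Lawrie \cite{JL}). We use these
two devices in Proposition \ref{lock}, combined with Volterra's classical
logarithmic Lyapunov function. Our constructions rely on topological shooting, as
in C\^ote, Martel and Merle \cite{CMM}.

\bigskip

The paper is divided as follows:\\
- In Section \ref{S2}, we construct chains of walls, show that every solution
approaches them, and state the equations satisfied by their parameters.\\
- In Section \ref{S3}, we prove these equations and the related estimates.\\
- In Section \ref{S4}, we analyze the resulting Toda systems.\\
- In Section \ref{S5}, we conclude the proofs of the three theorems.\\
Two appendices deal with the linearized operator, the Cauchy problem and the
stationary solutions.

\section{Approaching a chain of walls}\label{S2}

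We denote by $\|\cdot\|$ and $\la\cdot,\cdot\ra$ the norm and the inner product of
$L^2(\R)$, and put $m^\perp=(m_1,m_2)$. We fix an upper bound $E_0$ for the
energy. Constants may depend on $\alpha,\beta,\kappa_1,\kappa_2,E_0$, and
$\eta\in(0,\frac12]$ may decrease from one statement to the next.

We go through 4 steps:\\
- In Section \ref{S21}, we collect the facts we need on the flow and on its
equilibria.\\
- In Section \ref{S22}, we define the chains.\\
- In Section \ref{S23}, we decompose maps with small $\tau(m)$ into a chain and a
remainder.\\
- In Section \ref{S24}, we describe the dynamics near a chain.

\subsection{The flow and its stationary solutions}\label{S21}

Throughout the paper, $\delta=\|\tau(m)\|$. Along a solution we write $\delta(t)$
and $E(t)$.

\begin{proposition}[The Cauchy problem]\label{cauchy}
For $m_0\in\cE$, equation \eqref{llg} has a unique solution with $m(0)=m_0$,
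$m-m_0\in C([0,\infty),H^1)$ and $\partial_tm,m''\in L^2_{loc}([0,\infty),L^2)$. It
is smooth for $t>0$, and depends continuously on $m_0$, locally uniformly in time.
Moreover $\dot E=-\alpha\delta^2$, and
\begin{equation}\label{smooth}
\delta(t)^2\lesssim E(t-1)-E(t)\quad(t\ge1),\qquad
\delta(t)^2\lesssim\delta(0)^2+E(0)-E(t)\quad(t\ge0).
\end{equation}
In particular $\delta(t)\to0$ as $t\to\infty$.
\end{proposition}

Let $M\in\cE$ be smooth, with bounded derivatives and $\tau(M)\in L^2$. Let $P_M$ be
the orthogonal projection on $T_M\mathbb S^2$, and $D_x=P_M\partial_x$. The
linearized operator acts on tangent fields by
\begin{equation}\label{defL}
L_Mv=-D_x^2v-|M'|^2v+(v\cdot M')M'+P_M\Lambda v-(\Lambda M\cdot M)v .
\end{equation}
If $v$ is tangent and small in $H^1$, and $m=v+\sqrt{1-|v|^2}\,M$, then Taylor's
formula and the bound $\|v'\|_{L^4}^2\lesssim\|v\|_{H^1}\|v\|_{H^2}$ give
\begin{gather}
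\|P_M\tau(m)-\tau(M)+L_Mv\|\lesssim\|v\|_{H^1}\|v\|_{H^2},\label{exptau}\\
E(m)=E(M)-\la\tau(M),v\ra+\tfrac12\la L_Mv,v\ra+O(\|v\|_{H^1}^3).\label{expE}
\end{gather}

The equation $\tau(m)=0$ is Neumann's integrable system. Put
$\ell_{ab}=m_am_b'-m_bm_a'$ and $\kappa_3=0$. In the biaxial case, we introduce
Uhlenbeck's first integrals (see Moser \cite{Mo}) and the associated vector fields,
for $a=1,2$:
\begin{equation}\label{defI}
I_a=\frac{\kappa_a^2}2\Big(\sum_{b\ne a}\frac{\ell_{ab}^2}{\kappa_a^2-\kappa_b^2}
-m_a^2\Big),\qquad
Y_a=\kappa_a^2\sum_{b\neq a}\frac{\ell_{ab}\,(m_ae_b-m_be_a)}{\kappa_a^2-\kappa_b^2},
\end{equation}
where $b\in\{1,2,3\}$. For any smooth map into the sphere, we have
$\ell_{ab}'=(\kappa_b^2-\kappa_a^2)m_am_b+m_a\tau_b-m_b\tau_a$ and
$\sum_b\ell_{ab}m_b=-m_a'$. Hence
\begin{equation}\label{noether}
I_a'=\tau(m)\cdot Y_a,\qquad Y_1+Y_2=m'.
\end{equation}
In the uniaxial case, we use instead
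\begin{equation}\label{noether2}
\tfrac12\big(|m'|^2-\Lambda m\cdot m\big)'=\tau(m)\cdot m',\qquad
\ell_{12}'=\tau(m)\cdot(e_3\times m).
\end{equation}
The first of these two identities holds in both cases. For $m\in\cE$ it implies
\begin{equation}\label{point}
|m'|^2\le\Lambda m\cdot m+2\delta\|m'\| .
\end{equation}

\begin{lemma}[Stationary solutions]\label{static}
(i) The nonconstant stationary solutions in $\cE$ are those listed in the
introduction. Each of them determines its signs and parameters.\\
(ii) For such a solution $Q$, the kernel of $L_Q$ is spanned by the derivatives of
$Q$ with respect to its parameters. For Bloch walls and for the walls \eqref{wall},
$L_Q\ge0$.\\
(iii) For a pair, $Y_a=\kappa_a\partial_{\xi_a}\cP$, and
\[
\|\partial_{\xi_a}\cP\|^2=2/\kappa_a,\qquad
\la\partial_{\xi_1}\cP,\partial_{\xi_2}\cP\ra
=\la\cP\times\partial_{\xi_1}\cP,\partial_{\xi_2}\cP\ra=0 .
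\]
These relations persist when the signs of the components are changed.
\end{lemma}

Proposition \ref{cauchy} and Lemma \ref{static} are proved in Appendix \ref{AB}.

\subsection{Construction of the chains}\label{S22}

A \emph{type} consists of a sign $\omega$, of integers $k_1,k_2\ge0$ and, in the
biaxial case, of signs $\eps_{a,j}$ for $a=1,2$ and $1\le j\le k_a$. In the uniaxial
case, $k_2=0$, $k=k_1$, and we often drop the index $a$. We put
\[
o_j=(-1)^j\omega,\qquad E_*=2\kappa_1k_1+2\kappa_2k_2,
\]
and only consider the finitely many types with $E_*\le E_0$.

The \emph{parameter} $p$ consists of real numbers $y_{a,j}=\kappa_az_{a,j}$ and, in
the uniaxial case, of angles $\varphi_j\in\R/2\pi\mathbb Z$. We call the $z_{a,j}$
the centers. In the biaxial case, $\varphi_{a,j}\in\{0,\pi\}$ is the constant defined
by $e^{i\varphi_{a,j}}=\eps_{a,j}$. We set
\begin{equation}\label{defq}
\zeta_{a,j}=y_{a,j}+i\varphi_{a,j},\qquad
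q_{a,j}=-e^{\zeta_{a,j}-\zeta_{a,j+1}}\quad(1\le j<k_a),\qquad q_{a,0}=q_{a,k_a}=0,
\end{equation}
\[
J(p)=\sum_{a,j}|q_{a,j}|,\qquad \cW(p)=8\sum_{a,j}\kappa_a\Re q_{a,j}.
\]
We always assume that $J$ is small. This puts no restriction on the differences
$z_{1,j}-z_{2,l}$. Note that $J\equiv0$ when $k_1,k_2\le1$.

We regard $\bar\R=[-\infty,\infty]$ as a compact interval, with the smooth coordinate
$\theta=2\arctan e^\xi\in[0,\pi]$. The functions $\sech$ and $\tanh$, the
translations, and the vector field $\partial_\xi=\sin\theta\,\partial_\theta$ are
smooth on $\bar\R$. Dividing by $\cosh\xi_1\cosh\xi_2$ in \eqref{pair}, we see that
$\cP$ is smooth on $\bar\R^2$. If $\tanh d=\kappa_1/\kappa_2$, then
\begin{equation}\label{edges}
\begin{aligned}
\cP(\xi,\pm\infty)&=\pm\big(\sech(\xi\mp d),0,\tanh(\xi\mp d)\big),\\
\cP(\pm\infty,\xi)&=\big(0,\sech(\xi\mp d),\pm\tanh(\xi\mp d)\big).
\end{aligned}
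\end{equation}
Let $\Gamma_a\subset\bar\R^{k_a}$ be the broken line whose $j$-th edge is
\[
\{(+\infty,\dots,+\infty,\xi_{a,j},-\infty,\dots,-\infty):\xi_{a,j}\in\bar\R\}.
\]
This edge joins the vertex $j-1$ to the vertex $j$. If $k_a=0$, then $\Gamma_a$ is a
single vertex. We define a map $f$ from the grid $\Gamma=\Gamma_1\times\Gamma_2$ to
$\mathbb S^2$. At the vertex $(j,l)$, it equals $o_{j+l}e_3$. In the uniaxial case,
$f=(e^{i\varphi_j}\sech\xi_j,o_j\tanh\xi_j)$ on the edge $j$. In the biaxial case,
$f$ is given by
\begin{equation}\label{deff}
\begin{array}{ll}
\big((-1)^l\eps_{1,j}\sech(\xi_{1,j}-2ld),\,0,\,o_{j+l}\tanh(\xi_{1,j}-2ld)\big)
&\mbox{on edge }j\times\mbox{vertex }l,\\[3pt]
\big(0,\,\eps_{2,l}\sech(\xi_{2,l}-2jd),\,o_{j+l}\tanh(\xi_{2,l}-2jd)\big)
&\mbox{on vertex }j\times\mbox{edge }l,\\[3pt]
D_{jl}\,\cP\big(\xi_{1,j}-(2l-1)d,\ \xi_{2,l}-(2j-1)d\big)
&\mbox{on edge }j\times\mbox{edge }l,
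\end{array}
\end{equation}
where $D_{jl}=\diag((-1)^l\eps_{1,j},\eps_{2,l},o_{j+l})$. These formulas are
compatible by \eqref{edges}. Thus every face of $\Gamma$ carries a family of
stationary solutions.

If $G$ is a function on $\Gamma_a$, with restriction $G_j$ to the edge $j$, we put
\[
\X_aG=G(\mbox{vertex }0)+\sum_{j=1}^{k_a}\big(G_j(\xi_{a,j})-G_j(-\infty)\big).
\]
This extends $G$ to $\bar\R^{k_a}$. Each $\X_a$ acts on one group of variables, the
other being frozen, and $\X=\X_1\X_2=\X_2\X_1$. The map $\X f$ is smooth on the cube
$\bar\R^{k_1+k_2}$ and equals $f$ on $\Gamma$. So $\cM=\X f/|\X f|$ is smooth near
$\Gamma$. In the biaxial case, \eqref{deff} shows that
\begin{equation}\label{vanish}
\cM_a=0\quad\mbox{whenever }(\xi_{a,j})_j\mbox{ is a vertex of }\Gamma_a .
\end{equation}
The curve $\xi_{a,j}(x)=\kappa_ax-y_{a,j}$ stays at distance $O(J^{1/2})$ from
$\Gamma$. We define the \emph{chain} with parameter $p$ by
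\[
M_p(x)=\cM(\xi(x)).
\]
We write $Z_{a,j}=\partial_{y_{a,j}}M_p$ and, in the uniaxial case,
$\tilde Z_j=\partial_{\varphi_j}M_p$. The letter $Z$ stands for any of these fields,
and $\cZ$ for their span. Uniformly in $p$, the fields $Z_{a,j},\tilde Z_j$ and their
derivatives are $O(\sech\xi_{a,j})$, and $M_p^\perp$, $M_p'$ and their derivatives are
$O(\sum\sech\xi_{a,j})$.

We say that $g(x,p)$ has the \emph{symbol} $G$ if $g=G(\xi(x),\varphi)$, with $G$
smooth near $\Gamma$. The fields $\partial_{\xi_{a,j}}$ are smooth and tangent to the
faces of the cube. Therefore every differential expression in $M_p$ has a symbol,
whose restriction to a face of $\Gamma$ is computed from the stationary solutions on
that face. In particular, the symbols of $\tau(M_p)$ and of
$L_{M_p}Z=-P_{M_p}\partial_p\tau(M_p)$ vanish on $\Gamma$.

\begin{lemma}[Symbols vanishing on the grid]\label{symbol}
If the symbol of $g$ vanishes on $\Gamma$, then $\|g\|_{L^\infty}\lesssim J$ and
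$\|g\|_{L^1}+\|g\|\lesssim J^{3/4}$. In particular,
\begin{equation}\label{resid}
\|\tau(M_p)\|_{L^\infty}\lesssim J,\qquad
\|\tau(M_p)\|+\|L_{M_p}Z\|\lesssim J^{3/4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $G$ be any smooth function on the cube, and fix $a$. Raise the variables
$\xi_{a,1},\xi_{a,2},\dots$ one after the other from $-\infty$ to their values. The
$j$-th increment of $G$ differs from $G_j(\xi_{a,j})-G_j(-\infty)$ by a mixed second
difference. Hence
\[
|G-\X_aG|\lesssim\sum_{i<j}(\pi-\theta_{a,i})\,\theta_{a,j}.
\]
Since $\theta\lesssim\min(1,e^{\xi})$ and $\pi-\theta\lesssim\min(1,e^{-\xi})$, the
right-hand side at $\xi(x)$ is at most
\[
C\sum_{i<j}e^{-(y_{a,j}-y_{a,i})}\,e^{-\kappa_a\dist(x,[z_{a,i},z_{a,j}])}.
\]
This function satisfies the required bounds. Now let $G$ be the symbol of $g$,
extended to the cube by a cut-off. Then $\X G=0$, so
$G=(G-\X_2G)+(\X_2G-\X_1\X_2G)$, and the estimate applies to both terms.
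\end{proof}

\begin{lemma}[Inner products]\label{gram}
Up to errors $O(J^\eta)$, the fields $Z$ are orthogonal, with squared norms
$2/\kappa_a$. Up to the same errors, all the products $\la M_p\times Z,Z^*\ra$ of
two such fields vanish, except for
$\la M_p\times Z_j,\tilde Z_j\ra=-\la M_p\times\tilde Z_j,Z_j\ra=2o_j/\kappa$ in the
uniaxial case.
\end{lemma}

\begin{proof}
These relations are exact for a pair, by Lemma \ref{static}, and for a single wall,
since $W\times(-\partial_\xi W)=o\,\partial_\varphi W$ for \eqref{wall}. This covers
the case $J\equiv0$. Otherwise, let $\ell$ be the smallest of the distances
$z_{a,j+1}-z_{a,j}$, so that $e^{-\kappa_2\ell}\le J$. Given a center $z$, at most one
other center lies at distance less than $\ell/2$ from it, and that center belongs to
the other family. For $|x-z|\le\ell/4$, the chain and its parameter derivatives are
thus within $O(e^{-\kappa_1\ell/4})$ of those of a wall or of a pair. Outside this
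interval, the fields attached to $z$ have $L^1$ norm $O(e^{-\kappa_1\ell/4})$.
\end{proof}

\subsection{Decomposition and modulation}\label{S23}

We say that a sequence $m_n\in\cE$, with a fixed limit at $-\infty$, \emph{has the
profiles $Q^1,\dots,Q^r$ at the points $x_n^1<\dots<x_n^r$} if:\\
- the $Q^i$ are nonconstant stationary solutions, and $x_n^{i+1}-x_n^i\to\infty$;\\
- $m_n(\cdot+x_n^i)\to Q^i$ in $H^1_{loc}$;\\
- the energy of $m_n$ outside $\bigcup_i[x_n^i-R,x_n^i+R]$ tends to $0$ as
$n\to\infty$ and then $R\to\infty$.\\
On each remaining interval, $m_n$ is then close in $H^1$ to one of $\pm e_3$. Hence
$Q^i(+\infty)=Q^{i+1}(-\infty)$. Moreover, two sequences with the same limit at
$-\infty$, the same profiles and the same points differ by $o(1)$ in $H^1$.

\begin{proposition}[Compactness]\label{compact}
(i) If $E(m_n)\le E_0$ and $\|\tau(m_n)\|\to0$, then along a subsequence there are a
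type and parameters $p_n$ such that $\|m_n-M_{p_n}\|_{H^1}+J(p_n)\to0$.\\
(ii) If two sequences of chains satisfy
$\|M_{p_n}-M_{p^*_n}\|_{H^1}+J(p_n)+J(p_n^*)\to0$, then they have the same type for
large $n$, and $p_n-p_n^*\to0$.
\end{proposition}

\begin{proof}
Consider first chains of a fixed type with $J(p_n)\to0$. After extraction, the
centers form bounded clusters whose mutual distances tend to infinity. Each cluster
contains at most one center of each family. So $M_{p_n}$ has profiles, given by the
corresponding edges and squares of $\Gamma$.

Conversely, take profiles with matching limits, and points with diverging
distances. Number the Bloch constituents from left to right, and likewise the N\'eel
constituents, a pair containing one of each. This assigns a face of $\Gamma$ to each
profile. By \eqref{deff} and Lemma \ref{static} (i), exactly one choice of the signs,
and one choice of $p_n$ up to $o(1)$, produces these profiles at these points. The
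uniaxial case is the same, with one family. This proves (ii), and reduces (i) to
showing that a subsequence of $m_n$ has profiles.

By \eqref{point}, $m_n'$ is bounded in $H^1$. So any sequence of translates of $m_n$
subconverges in $C^1_{loc}$ to a stationary solution in $\cE$. By \eqref{point}
again, there is $\nu\in(0,\frac12)$ such that, for large $n$,
\[
u_n:=|m_n'|^2+\Lambda m_n\cdot m_n\le\kappa_1^2/2\quad\mbox{wherever }|m_n^\perp|\le\nu .
\]
Select successively sequences of points where $|m_n^\perp|\ge\nu$, at diverging
distance from the previous ones. Each of them yields a profile of energy at least
$2\kappa_1$, so the process stops. For large $R$ and $n$, we then have
$|m_n^\perp|\le\nu$ on every remaining interval $I$. Multiplying
$-m_{n,a}''+(\kappa_a^2-u_n)m_{n,a}=-\tau_a(m_n)$ by $m_{n,a}$, we get
\[
\|m_n^\perp\|_{H^1(I)}^2\lesssim\|\tau(m_n)\|+\sum_{\partial I}|m_n^\perp|\,|m_n'|.
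\]
This tends to $0$ as $n\to\infty$ and then $R\to\infty$. Since
$|m_{n,3}'|\le|(m_n^\perp)'|$ on $I$, the proof is complete.
\end{proof}

For a small $\eps_0>0$, let $\cU$ be the open set of maps $m\in\cE$ such that
$\|m-M_p\|_{H^1}+J(p)<\eps_0$ for some type and some $p$. By Propositions
\ref{cauchy} and \ref{compact}, every solution with energy at most $E_0$ belongs to
$\cU$ for all large times.

\begin{lemma}[Modulation]\label{modul}
There is $C_0$ such that, for $\eps_0$ small, every $m\in\cU$ admits a unique type and
a unique $p$ for which $w=m-M_p$ satisfies
\[
w\perp\cZ,\qquad\|w\|_{H^1}+J(p)\le C_0\eps_0 .
\]
The type is locally constant, and $m\mapsto p$ is smooth, with differential uniformly
bounded on $L^2$.
\end{lemma}

\begin{proof}
Let $p^0$ be a parameter as in the definition of $\cU$. Near $p^0$, the differential
of $p\mapsto(\la m-M_p,Z\ra)_Z$ is close to minus the Gram matrix of Lemma
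\ref{gram}, and the second derivatives are uniformly bounded. The implicit function
theorem gives a zero at distance $O(\eps_0)$ from $p^0$, unique in a ball of fixed
radius. By Proposition \ref{compact} (ii), any other candidate has the same type and
lies in this ball, when $\eps_0$ is small.
\end{proof}

From now on, for $m\in\cU$, we write $M=M_p$, $J=J(p)$, $L=L_M$ and $v=P_Mw$. Thus
$m=v+\sqrt{1-|v|^2}M$ and $v\perp\cZ$. The norms of $v$ and $w$ in $H^1$, and in
$H^2$, are comparable.

\subsection{Dynamics near a chain}\label{S24}

Our first statement identifies $\cW$ as the interaction energy. It contains no term
coupling the two families.

\begin{proposition}[Interaction of the walls]\label{inter}
We have
\[
\la\tau(M_p),\partial_pM_p\ra=-\nabla\cW(p)+O(J^{3/2}),\qquad
E(M_p)=E_*+\cW(p)+O(J^{3/2}),\qquad J\lesssim|\nabla\cW|\lesssim J .
\]
\end{proposition}

\begin{lemma}[The linearized operator]\label{lin}
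There is $c_0>0$ such that the following holds for small $J$.\\
(i) If $v\in H^2$ is tangent and $v\perp\cZ$, then $\|Lv\|\ge c_0\|v\|_{H^2}$.\\
(ii) The spectral projector $\Pi_p$ of $L$ on $(-\infty,-c_0]$ has finite rank and is
continuous in $p$. If $v\perp\cZ$ and $\Pi_pv=0$, then
$\la Lv,v\ra\gtrsim\|v\|_{H^1}^2$.\\
(iii) If $k_2=0$, in particular in the uniaxial case, then $\Pi_p=0$.
\end{lemma}

\begin{proposition}[Control by the dissipation]\label{size}
Let $m\in\cU$. If $\delta\le1$, then
\begin{equation}\label{sz}
J\lesssim\delta,\qquad\|w\|_{H^2}\lesssim\delta+J^{3/4}\lesssim\delta^{3/4},\qquad
|E(m)-E_*|\lesssim J+\delta^2\lesssim\delta .
\end{equation}
If $\Pi_pv=0$, then, whatever the value of $\delta$,
\begin{equation}\label{lower}
E(m)\ge E_*+\cW(p)-CJ^{3/2}.
\end{equation}
\end{proposition}

By \eqref{sz}, there is $\delta_0\in(0,1)$ such that $\|w\|_{H^1}+J\le\eps_0/2$
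whenever $m\in\cU$ and $\delta\le\delta_0$. By continuity in $H^1$, we obtain:

\begin{corollary}[Trapping]\label{trap}
If a solution lies in $\cU$ and satisfies $\delta\le\delta_0$ on $[t_0,T)$, with
$T<\infty$, then $m(T)\in\cU$.
\end{corollary}

\begin{proposition}[Equations for the centers and the phases]\label{toda}
There is a smooth function $\hat p=p+O(\|w\|)$ of $m\in\cU$ with the following
property. Along a solution in $\cU$ with $\delta\le1$, we have
$|\dot p|\lesssim\delta$, and the quantities \eqref{defq}, evaluated at $\hat p$,
satisfy
\begin{equation}\label{eqtoda}
\dot\zeta_{a,j}=c_{a,j}\big(\bar q_{a,j-1}-\bar q_{a,j}\big)+O(\delta^{1+\eta}),
\end{equation}
where
\[
c_{a,j}=4\kappa_a^2\,\frac{\alpha^2+\beta^2}\alpha\ \mbox{ (biaxial case)},\qquad
c_j=4\kappa^2(\alpha+io_j\beta)\ \mbox{ (uniaxial case)}.
\]
\end{proposition}

The three propositions are proved in Section \ref{S3}, and Lemma \ref{lin} in
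Appendix \ref{AA}.

\section{Projection of the equation on the modes of the chain}\label{S3}

Each subsection contains the proof of one proposition of Section \ref{S24}.

\subsection{Forces between the walls}

\begin{proof}[Proof of Proposition \ref{inter}]
By \eqref{defq},
\begin{equation}\label{gradW}
\sum_{i\le j}\partial_{y_{a,i}}\cW=8\kappa_a\Re q_{a,j},\qquad
\sum_{i\le j}\partial_{\varphi_i}\cW=-8\kappa\Im q_j ,
\end{equation}
the second formula being relevant in the uniaxial case only. Hence $|\nabla\cW|$ is
comparable to $J$. We now compute the same partial sums for $\la\tau(M),Z\ra$. Fix $a$
and $j$. Put $x_j=\frac12(z_{a,j}+z_{a,j+1})$ if $j<k_a$, and $x_{k_a}=+\infty$.

\medskip

\textbf{Step 1: Reduction to a first integral.} Assume $\kappa_1<\kappa_2$, and
evaluate \eqref{defI} on $M$. The symbol of $Y_a+\kappa_a\sum_iZ_{a,i}$ vanishes on
$\Gamma$. This follows from Lemma \ref{static} (iii) on the squares, and from its
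limits \eqref{edges} on the edges. Lemma \ref{symbol} and the decay of the $Z_{a,i}$
give
\[
\Big\|\kappa_a\sum_{i\le j}Z_{a,i}+Y_a\mathbf 1_{\{x<x_j\}}\Big\|_{L^1}\lesssim J^{1/2}.
\]
By \eqref{resid} and \eqref{noether}, it follows that
\begin{equation}\label{flux}
\kappa_a\sum_{i\le j}\la\tau(M),Z_{a,i}\ra=-I_a(x_j)+O(J^{3/2}).
\end{equation}

\textbf{Step 2: Value of the first integral.} We claim that
\begin{equation}\label{Ival}
I_a(x_j)=8\kappa_a^2q_{a,j}+O(J^{3/2}).
\end{equation}
This is clear for $j=k_a$. Let $j<k_a$, $r=|q_{a,j}|^{1/2}$ and $b=3-a$. Near the
vertex $j$ of $\Gamma_a$, we use the smooth coordinates $s_-=e^{-\xi_{a,j}}$ and
$s_+=e^{\xi_{a,j+1}}$. At $x=x_j$ we have $s_\pm=r$, and the other variables of the
family $a$ are within $O(rJ)$ of their values at the vertex.

The function $I_a$ is a quadratic form in $(M_a,M_a')$, with coefficients having
symbols. By \eqref{vanish}, its symbol $\mathcal I$ vanishes to second order when the
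variables of the family $a$ are at a vertex, whatever the variables of the family $b$.
At the cost of an error $O(r^2J^{1/2})$, we may therefore put the other variables of
the family $a$ at their vertex values, and move the variables of the family $b$ to a
point $\xi_b\in\Gamma_b$.

On this set, both $\{s_-=0\}$ and $\{s_+=0\}$ lie in $\Gamma$, where $\mathcal I=0$
by \eqref{noether}. Hence
\[
\mathcal I=s_-s_+\,h(s_-,s_+,\xi_b),
\]
with $h$ continuous, and smooth on each edge of $\Gamma_b$. In the same way, the symbol
of $\tau(M)$ is $O(s_-s_+)$. The symbol of $Y_a$ is $O(s_-+s_+)$, by \eqref{vanish}.
Since $\partial_x(s_-s_+)=0$, dividing the identity $I_a'=\tau(M)\cdot Y_a$ by
$s_-s_+$ and letting $s_\pm\to0$ gives $\partial_xh(0,0,\xi_b)=0$. Thus
$h(0,0,\cdot)$ is constant on each edge of $\Gamma_b$, and so on $\Gamma_b$.

We compute this constant at the vertex $0$ of $\Gamma_b$. There $M_b=0$ and
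\[
M_a=2\eps_{a,j}s_-+2\eps_{a,j+1}s_++O(s_-^2+s_+^2),\qquad M_3^2=1+O(s_-^2+s_+^2).
\]
Up to cubic terms,
$\mathcal I=\frac12\big((M_a')^2-\kappa_a^2M_a^2\big)
=-8\kappa_a^2\eps_{a,j}\eps_{a,j+1}s_-s_+$.
This proves \eqref{Ival}. Together with \eqref{gradW} and \eqref{flux}, it gives the
first formula of the proposition.

\medskip

\textbf{Step 3: The uniaxial case.} Here $M'=-\kappa\sum Z_i$ and
$e_3\times M=\sum\tilde Z_i$, so Step 1 applies to the two identities
\eqref{noether2}. At $x_j$, up to errors $O(J)$,
\[
M_1+iM_2=2r(e^{i\varphi_j}+e^{i\varphi_{j+1}}),\qquad
(M_1+iM_2)'=2\kappa r(e^{i\varphi_{j+1}}-e^{i\varphi_j}),\qquad M_3'=0 .
\]
Hence $\frac12(|M'|^2-\Lambda M\cdot M)=8\kappa^2\Re q_j$ and
$\ell_{12}=8\kappa\Im q_j$ at $x_j$, up to $O(J^{3/2})$. With the same error,
$\sum_{i\le j}\la\tau(M),Z_i\ra=-8\kappa\Re q_j$ and
$\sum_{i\le j}\la\tau(M),\tilde Z_i\ra=8\kappa\Im q_j$, as required by \eqref{gradW}.

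\medskip

\textbf{Step 4: The energy.} We have shown that the gradient of $E(M_p)-\cW(p)$ is
$O(J^{3/2})$. Integrate it along the ray $z_{a,j}+\lambda(j+a/3)$, $\lambda\ge0$. On
this ray $J\le J(p)e^{-\kappa_1\lambda}$, and all the walls separate, so the energy
tends to $E_*$. This yields the second formula.
\end{proof}

\subsection{Size of the remainder}

\begin{proof}[Proof of Proposition \ref{size}]
If $\delta\le1$, then $m''\in L^2$ by \eqref{point}, so $v\in H^2$. Since
$\|v\|_{H^1}$ is small, Lemma \ref{lin} (i), \eqref{exptau} and \eqref{resid} give
$\|v\|_{H^2}\lesssim\delta+J^{3/4}$. Next, test \eqref{exptau} against $Z$. Using
$|\la Lv,Z\ra|\lesssim J^{3/4}\|v\|$ and Proposition \ref{inter}, we obtain
\begin{equation}\label{force}
\la\tau(m),\partial_pM_p\ra=-\nabla\cW(p)+O(J^{3/2}+\delta^2).
\end{equation}
Therefore $J\lesssim\delta+J^{3/2}$, and so $J\lesssim\delta$. The energy bound in
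\eqref{sz} follows from \eqref{expE} and Proposition \ref{inter}. Finally, if
$\Pi_pv=0$, then \eqref{expE} and Lemma \ref{lin} (ii) give
\[
E(m)-E(M)\ge c\|v\|_{H^1}^2-CJ^{3/4}\|v\|\ge-CJ^{3/2}.\qedhere
\]
\end{proof}

\subsection{Equations for the modulation parameters}

\begin{proof}[Proof of Proposition \ref{toda}]
By Lemma \ref{modul}, $|\dot p|\lesssim\|\partial_tm\|\lesssim\delta$. We write
\eqref{llg} in Gilbert's form
\[
\alpha\,\partial_tm-\beta\,m\times\partial_tm=(\alpha^2+\beta^2)\,\tau(m).
\]
Replacing $m\times$ by $M\times$ costs $O(\delta^{7/4})$ in $L^2$. Insert
$\partial_tm=\dot p\cdot\partial_pM+\partial_tw$, and test against the fields $Z$.
By Lemma \ref{gram}, the terms in $\dot p$ give $N\dot p+O(J^\eta\delta)$, where $N$
is a constant invertible matrix. It multiplies $\dot y_{a,j}$ by $2\alpha/\kappa_a$ in
the biaxial case. In the uniaxial case, it multiplies $\dot y_j+i\dot\varphi_j$ by
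$2(\alpha-io_j\beta)/\kappa$. The terms in $\partial_tw$ give
$\dot g+O(|\dot p|\,\|w\|)$, where
\[
g=\la\alpha w-\beta M\times w,\ \partial_pM\ra .
\]
Put $\hat p=p+N^{-1}g$. By \eqref{force} and \eqref{sz}, and since
$|\nabla\cW(p)-\nabla\cW(\hat p)|\lesssim J\|w\|$, we get
\[
N\,\frac{d\hat p}{dt}=-(\alpha^2+\beta^2)\nabla\cW(\hat p)+O(\delta^{1+\eta}).
\]
By \eqref{gradW}, the component of $-\nabla\cW$ attached to $(a,j)$ is
$8\kappa_a(\bar q_{a,j-1}-\bar q_{a,j})$ in complex notation. This is \eqref{eqtoda}.
\end{proof}

\section{Asymptotic behavior of the Toda systems}\label{S4}

The analysis has 3 parts:\\
- In Subsection \ref{S41}, we find the size of the interaction, for all $\alpha$ and
$\beta$.\\
- In Subsection \ref{S42}, we give a condition under which the rescaled system
converges.\\
- In Subsection \ref{S43}, we exhibit a regime where it does not.

\subsection{Decay of the interaction}\label{S41}

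Consider a solution. For large times, it lies in $\cU$, has a fixed type, and
satisfies $\delta\le1$. In this subsection, constants may depend on the solution.

\begin{proposition}[Decay rates]\label{decay}
If $k_1,k_2\le1$, then $m(t)$ converges exponentially in $H^1$ to a stationary
solution. Otherwise, $J$ and $E(t)-E_*$ are comparable to $1/t$ for large $t$, and
\[
\|w\|_{H^2}\lesssim t^{-3/8},\qquad|y_{a,j}|\lesssim\log t,\qquad
\int_t^\infty\delta^{1+\eta}\lesssim t^{-\eta}.
\]
\end{proposition}

\begin{proof}
By \eqref{sz}, the function $e=E-E_*$ decreases to $0$. If $J\equiv0$, then
$e\lesssim\delta^2=-\dot e/\alpha$. So $e$ decays exponentially, and so do $\delta$,
$w$ and $\dot p$, by \eqref{smooth} and \eqref{sz}.

In general $\dot e\le-ce^2$, so $\alpha\int_t^\infty\delta^2=e\lesssim1/t$. By
\eqref{smooth}, $\delta\lesssim t^{-1/2}$, which bounds $w$. H\"older's inequality
gives
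\begin{equation}\label{dyadic}
\int_t^{2t}\delta\lesssim1,\qquad\int_t^{2t}\delta^{1+\eta}\lesssim t^{-\eta}.
\end{equation}
Summing over dyadic intervals, we obtain the other two displayed bounds. By
\eqref{dyadic}, $p$ varies by $O(1)$ on $[t,2t]$. Hence
$tJ(t)^2\lesssim\int_t^{2t}\delta^2\lesssim1/t$, that is $J\lesssim1/t$.

For the lower bound, put $\hat J=J(\hat p)$. By \eqref{eqtoda},
$\frac d{dt}\log\hat J\ge-C\hat J-C\delta^{1+\eta}$. The function
$K=\hat J\exp(-C\int_t^\infty\delta^{1+\eta})$ is comparable to $J$ and satisfies
$\dot K\ge-C'K^2$. Thus $J\gtrsim1/t$, and $e\gtrsim\int_t^\infty J^2\gtrsim1/t$.
\end{proof}

\subsection{A Lyapunov functional in logarithmic time}\label{S42}

Let $k\ge2$, and let $c_1,\dots,c_k$ be complex numbers with positive real part. For
$h\in\C^{k-1}$, with $h_0=h_k=0$, we put
\[
(Ah)_j=(c_j+c_{j+1})h_j-c_jh_{j-1}-c_{j+1}h_{j+1}.
\]
Since $\sum\bar h_j(Ah)_j=\sum c_j|h_j-h_{j-1}|^2$, the matrix $A$ is invertible.
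Define $\rho\in\C^{k-1}$ by $A\bar\rho=(1,\dots,1)$, and put $\sigma_j=j(k-j)/2$. We
consider the condition
\begin{equation}\label{H}
\rho_j\ne0\mbox{ for all }j,\quad\mbox{and}\quad
H(h)=\Re\sum_j\frac{\sigma_j}{\rho_j}\,h_j(A\bar h)_j\ \mbox{ is positive definite.}
\end{equation}
If all the $c_j$ equal $c>0$, then $A/c$ is the discrete Dirichlet Laplacian,
$\rho=\sigma/c$ and $H(h)=c^2\sum|h_j-h_{j-1}|^2$. So \eqref{H} holds in this case.
The condition is open, and invariant under multiplication of the $c_j$ by a positive
number. Hence it holds for $c_j=4\kappa^2(\alpha+io_j\beta)$ when $|\beta|<b_k\alpha$,
for some $b_k>0$. For $k=2$ we have $A=8\kappa^2\alpha$, and we may take $b_2=\infty$.

\begin{proposition}[Locking]\label{lock}
Assume \eqref{H}. Let $\zeta_1,\dots,\zeta_k$ be $C^1$ functions, define $q_j$ by
\eqref{defq}, and assume that, for large $t$,
\[
\dot\zeta_j=c_j(\bar q_{j-1}-\bar q_j)+r_j,\qquad|q|\lesssim1/t,\qquad
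\int_t^\infty|r|\lesssim t^{-\eta}.
\]
Then $tq_j\to\rho_j$, and $\zeta_j=\mu_j\log t+\zeta_j^\infty+O(t^{-\eta'})$ for some
$\eta'>0$. The numbers $\mu_j$ are determined by $\mu_{j+1}-\mu_j=1$ and
$\sum\mu_j/c_j=0$.
\end{proposition}

\begin{proof}
Put $s=\log t$, $U=tq$ and $g_j=t(r_j-r_{j+1})$. Then $U$ is bounded,
$\int_s^\infty|g|\lesssim e^{-\eta s}$, and
\begin{equation}\label{LV}
\frac{dU_j}{ds}=U_j\big(1-(A\bar U)_j+g_j\big)=U_j\big(g_j-(A(\bar U-\bar\rho))_j\big).
\end{equation}
We introduce the functional
\[
\mathcal G(U)=\sum_j\sigma_j\Big(\Re\frac{U_j}{\rho_j}-\log|U_j|\Big).
\]
It is bounded from below along the solution. By \eqref{LV},
\begin{equation}\label{dG}
\frac d{ds}\mathcal G(U)
=\Re\sum_j\frac{\sigma_j}{\rho_j}(U_j-\rho_j)\big(g_j-(A(\bar U-\bar\rho))_j\big)
=-H(U-\rho)+O(|g|).
\end{equation}
Therefore $\Phi(s)=\int_s^\infty|U-\rho|^2$ is finite. By \eqref{LV}, the derivative
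of $|U-\rho|^2$ is integrable, so $U\to\rho$.

Since $\rho$ is a critical point of $\mathcal G$, integrating \eqref{dG} over
$[s,\infty)$ gives
\[
\Phi(s)\lesssim|U(s)-\rho|^2+e^{-\eta s}=-\frac{d\Phi}{ds}+e^{-\eta s}.
\]
Thus $\Phi$ decays exponentially. So does $\int_s^\infty|U-\rho|$, by the
Cauchy--Schwarz inequality on unit intervals. With
$\mu_j=c_j(\bar\rho_{j-1}-\bar\rho_j)$, we have
$\frac{d\zeta_j}{ds}=\mu_j+O(|U-\rho|)+tr_j$, and the expansion follows by
integration. Finally $\mu_{j+1}-\mu_j=(A\bar\rho)_j=1$, and the sum of the
$\mu_j/c_j$ telescopes.
\end{proof}

\subsection{A winding regime for five walls}\label{S43}

Consider the uniaxial case with $k=5$, and choose $\omega$ so that $\omega\beta>0$. Put
\[
\epsilon=\alpha/|\beta|,\qquad c=\epsilon+i,\qquad U_j=4\kappa^2|\beta|\,t\,q_j .
\]
Then $c_2=c_4=4\kappa^2|\beta|c$ and $c_1=c_3=c_5=\bar c_2$. Under the symmetry
$\zeta_{6-j}=-\zeta_j$, we have $q_3=q_2$ and $q_4=q_1$. Without the error terms,
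\eqref{eqtoda} gives, with $s=\log t$,
\begin{equation}\label{five}
\frac{dU_j}{ds}=U_jF_j(U),\qquad F_1=1-2\epsilon\bar U_1+c\bar U_2,\qquad
F_2=1+c(\bar U_1-\bar U_2).
\end{equation}

\begin{lemma}[An isolating block]\label{block}
For small $\epsilon$, there are $h>0$ and smooth functions $u_0,u_1,u_2$ of
$(U_1,U_2)\in\C\times\C^*$ with the following properties.\\
(i) The set $\mathcal B=\{\max|u_i|\le h\}$ is a compact subset of $(\C^*)^2$, on which
$(u_0,u_1,u_2,\arg U_2)$ are coordinates ranging over
$[-h,h]^3\times\R/2\pi\mathbb Z$.\\
(ii) Along \eqref{five}, $|u_0|$ has positive derivative on the faces $|u_0|=h$ of
$\mathcal B$. For $i=1,2$, $|u_i|$ has negative derivative on the faces $|u_i|=h$.\\
(iii) On $\mathcal B$, we have $\Im F_2\ge\frac1{3\epsilon}$.
\end{lemma}

\begin{proof}
Let $\lambda=U_1-(c/\bar c)\bar U_2$. The terms in $U_1\bar U_2$ cancel in its
derivative, and we find
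\[
\frac{d\lambda}{ds}=\lambda-2\epsilon|U_1|^2+c|U_2|^2,\qquad
F_2=1+c\bar\lambda+2i\Im(\bar cU_2).
\]
Put $\Xi=(2\epsilon\Re\lambda,\ \Im\lambda,\ \log|U_2|)$. For bounded $\Xi$, uniformly
in $\arg U_2$, we have $2\epsilon U_1=\Xi_1+O(\epsilon)$. Hence
\[
\frac{d\Xi_1}{ds}=\Xi_1-\Xi_1^2+O(\epsilon),\qquad
\frac{d\Xi_2}{ds}=\Xi_2+e^{2\Xi_3},\qquad
\frac{d\Xi_3}{ds}=1+\frac{\Xi_1}2+\Xi_2,
\]
and $\Im F_2=\frac{\Xi_1}{2\epsilon}+O(1)$. Without the term $O(\epsilon)$, this system
has the equilibrium $\Xi^*=(1,-\frac32,\frac12\log\frac32)$. Its eigenvalues are
\[
\frac{1+\sqrt{13}}2>0,\qquad-1,\qquad\frac{1-\sqrt{13}}2<0 .
\]
Let $u_0,u_1,u_2$ be the coordinates of $\Xi-\Xi^*$ in a corresponding eigenbasis.
Choose $h$ so small that the linear terms dominate on the faces, and that
$\Xi_1\ge\frac34$ on the cube. The three properties then hold for small $\epsilon$.
\end{proof}

\section{Conclusion of the proofs}\label{S5}

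We first describe an arbitrary solution. The last two subsections contain the
constructions.

\subsection{Description of all solutions}

\textit{The biaxial case.} If $k_1,k_2\le1$, then \eqref{res1} follows from
Proposition \ref{decay}. Otherwise, Propositions \ref{toda} and \ref{decay} allow us to
apply Proposition \ref{lock} to each family with $k_a\ge2$. If $k_a=1$, we simply
integrate \eqref{eqtoda}. Since $\hat p-p=O(t^{-3/8})$, we get
\[
z_{a,j}(t)=\frac1{\kappa_a}\Big(j-\frac{k_a+1}2\Big)\log t+z_{a,j}^\infty+O(t^{-\eta}).
\]
The convergence of $tq_{a,j}$ to the positive number $\sigma_j/c_{a,j}$ means that
\begin{equation}\label{gaps}
\eps_{a,j+1}=-\eps_{a,j},\qquad
\kappa_a(z_{a,j+1}-z_{a,j})
=\log\frac{8\kappa_a^2(\alpha^2+\beta^2)\,t}{\alpha\,j(k_a-j)}+O(t^{-\eta}).
\end{equation}
Let $v\in\cV_1\cup\cV_2$. One or two centers stay at bounded distance from
$v\log t$. They determine an edge or a square of $\Gamma$. Let $Q_v$ be the stationary
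solution on this face with centers $z_{a,j}^\infty$. Consider the interval of points
which are closer to $v\log t$ than to the other points of $(\cV_1\cup\cV_2)\log t$.
There, the functions $\sech\xi_{a,j}$ attached to the remaining centers are
$O(t^{-\eta})$ in $H^1$. So, on this interval, both $M_{p(t)}$ and the superposition in
\eqref{res1} equal $Q_v(\cdot-v\log t)+O(t^{-\eta})$ in $H^1$. Together with the bound
on $w$, this proves \eqref{res1}.

\medskip

\textit{The uniaxial case.} The superposition in \eqref{res2} has the symbol $\X f$,
which agrees with $\cM$ on $\Gamma$. By Lemma \ref{symbol}, it differs from $M_p$ by
$O(J^{3/4})$ in $H^1$. The estimates of Theorem \ref{th2} thus follow from Proposition
\ref{decay}.

If $|\beta|<b_k\alpha$, Proposition \ref{lock} applies. Writing
$\mu_j=j-\frac{k+1}2+\mu$, we have
\[
\sum_j(\alpha-io_j\beta)\Big(j-\frac{k+1}2+\mu\Big)=0 .
\]
For odd $k$, the symmetry $o_{k+1-j}=o_j$ gives $\mu=0$. For even $k$, we have
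$\sum o_j=0$ and $\sum jo_j=\omega k/2$, so $\mu=i\omega\beta/(2\alpha)$. This is item
(i) of Theorem \ref{th3}.

\subsection{Every number of walls occurs}

When $J\equiv0$, stationary solutions give the required examples. Fix any other type,
with $\eps_{a,j+1}=-\eps_{a,j}$ in the biaxial case, and take $E_0=E_*+1$. Let $h>0$ be
small, and fix $p^0$ with $J(p^0)\le h^4$. We define a compact family of data
$m_b\in\cU$, and a continuous map $\Theta$ on the part of $\cU$ of this type.

\medskip

- \textit{Uniaxial case.} Here $b$ ranges over the torus
$(\R/2\pi\mathbb Z)^{k-1}$. We let $m_b$ be the chain with the centers of $p^0$,
$\varphi_1=0$ and $\arg q_j=b_j$. We put $\Theta(m)=(\arg q_j)_j$, so that
$\Theta(m_b)=b$.

\medskip

- \textit{Biaxial case.} The set $\{J\le C_0\eps_0\}$ is convex. Over it, the range of
$\Pi_p$ therefore has a continuous orthonormal basis $\Psi_1(p),\dots,\Psi_n(p)$,
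possibly empty. We put $\Theta(m)=(\la v,\Psi_i(p)\ra)_i\in\R^n$. For $|b|\le h$, let
$v_b$ be the orthogonal projection of $\sum b_i\Psi_i(p^0)$ on $\cZ^\perp$, and let
$m_b=v_b+\sqrt{1-|v_b|^2}M_{p^0}$. By \eqref{resid}, $\la\Psi_i,Z\ra=O(h^3)$. Hence
$\Theta(m_b)=b+O(h^4)$. By \eqref{expE}, when $|b|=h$,
\[
E(m_b)\le E_*-\tfrac12c_0h^2+O(h^3)<E_* .
\]

In both cases $\|\tau(m_b)\|\lesssim h$ and $|E(m_b)-E_*|\lesssim h^2$. Moreover, if
$\Theta(m)=0$, then $\Pi_pv=0$ and $q_{a,j}>0$ for $1\le j<k_a$, so that
$\cW\ge8\kappa_1J>0$. By \eqref{lower},
\begin{equation}\label{barrier}
\Theta(m)=0\quad\Longrightarrow\quad E(m)>E_* .
\end{equation}

Let $m_b(t)$ be the solution with data $m_b$, and let $T(b)\in[0,\infty]$ be the first
time at which its energy is at most $E_*$. By \eqref{smooth}, $\delta\lesssim h$ up to
that time. By Corollary \ref{trap}, the solution stays in $\cU$ until then.

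Assume that $T(b)<\infty$ for all $b$. The energy is strictly decreasing in this part
of $\cU$, because $\delta\gtrsim J>0$. Hence $T$ is continuous. The maps
\[
b\mapsto\Theta\big(m_b(\lambda T(b))\big),\qquad0\le\lambda\le1,
\]
form a homotopy. On the torus, it starts from the identity. On the ball, it is
stationary on the boundary, where $T=0$, and close to the identity there. By degree
theory, the map at $\lambda=1$ takes the value $0$ (this is trivial if $n=0$). This
contradicts \eqref{barrier}. So $T(b)=\infty$ for some $b$, and this solution keeps the
prescribed type forever. The proof of Theorem \ref{th2} is complete.

\medskip

It remains to prove the openness statement in Theorem \ref{th1}. Take a solution with
$k_2=0$. Its signs alternate by \eqref{gaps}, and $\Pi_p=0$. So \eqref{lower} gives
$E\ge E_*$ on the part of $\cU$ of this type. Choose $t_1$ so large that $m(t_1)$ lies
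in this part, and that $E(t_1-1)-E_*$ is much smaller than $\delta_0^2$. The same holds
for all nearby data. By \eqref{smooth}, the corresponding solutions satisfy
$\delta\le\delta_0$ for $t\ge t_1$, as long as they remain in $\cU$. By Corollary
\ref{trap}, they never leave it. This completes the proof of Theorem \ref{th1}.

\subsection{A solution with an unbounded relative phase}

We prove item (ii) of Theorem \ref{th3}, with the notation of Subsection \ref{S43}. The
number $\epsilon$ is fixed as in Lemma \ref{block}, and $E_0=10\kappa+1$.

\medskip

\textbf{Step 1: Symmetric data.} The map $m(x)\mapsto\diag(1,-1,-1)\,m(-x)$ preserves
\eqref{llg}. It sends the five-wall chain with parameters $\zeta_j$ to the chain with
parameters $-\zeta_{6-j}$. By uniqueness in Proposition \ref{cauchy} and in Lemma
\ref{modul}, a solution issued from a symmetric chain has a symmetric parameter $p(t)$,
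as long as it lies in $\cU$.

Let $t_0=e^{s_0}$ be large. For $b\in[-h,h]$, we take as data at time $t_0$ the
symmetric chain with $\zeta_3=0$ whose coordinates in $\mathcal B$ are
$(u_0,u_1,u_2,\arg U_2)=(b,0,0,0)$. At this time, we have $\hat p=p$,
$\delta\lesssim t_0^{-3/4}$ and $|E-E_*|\lesssim1/t_0$. Let $U_1,U_2$ be computed from
$\hat p(t)$. Since $p$ is symmetric, $q_3(\hat p)-q_2(\hat p)=O(J\|w\|)$. So, while the
solution lies in $\cU$ with $\delta\le1$, Proposition \ref{toda} gives
\[
\frac{dU_j}{ds}=U_j\big(F_j(U)+g_j\big),\qquad|g|\lesssim t\,\delta^{1+\eta}.
\]
We remove the error term by setting
\begin{equation}\label{tilde}
\tilde U_j(s)=U_j(s)\exp\Big(-\int_{s_0}^sg_j\Big)
=U_j(s_0)\exp\Big(\int_{s_0}^sF_j(U)\Big).
\end{equation}
The last expression shows that $\tilde U$ depends continuously on $(s,b)$.

\medskip

\textbf{Step 2: Bootstrap.} Assume that, on an interval $[t_0,T]$,
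\[
\tilde U\in\mathcal B,\qquad\delta\le\delta_0,\qquad\int|g|\,ds\le1 .
\]
The solution then lies in $\cU$, and $J\lesssim1/t$. Here and below, the constants do
not depend on $t_0$, $T$ and $b$. By \eqref{lower} and Lemma \ref{lin} (iii), the
function $e=E-E_*$ satisfies $e\ge-C/t$. We also have $\dot e\le-C^{-1}e^2$ and
$e(t_0)\lesssim1/t_0$, whence $e\le C/t$. Therefore $\int_t^T\delta^2\lesssim1/t$ on
this interval. By \eqref{smooth}, and as in \eqref{dyadic}, we obtain
\[
\delta\lesssim t_0^{-1/2},\qquad
\int|g|\,ds\lesssim\int_{t_0}^T\delta^{1+\eta}\,dt\lesssim t_0^{-\eta}.
\]
For large $t_0$, this improves the last two assumptions. They consequently hold for as
long as $\tilde U$ remains in $\mathcal B$. During that time, by \eqref{tilde},
\begin{equation}\label{pert}
\frac{d\tilde U_j}{ds}=\tilde U_j\big(F_j(\tilde U)+O(t_0^{-\eta})\big).
\end{equation}

\textbf{Step 3: Shooting.} For large $t_0$, the strict inequalities of Lemma
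\ref{block} (ii) persist for \eqref{pert}. So $\tilde U$ can leave $\mathcal B$ only
through one of the faces $u_0=\pm h$, and it does so transversally. The two sets of
values of $b$ which lead to these exits are open and disjoint, and they contain $h$ and
$-h$ respectively. Since $[-h,h]$ is connected, there is a value of $b$ for which
$\tilde U$ stays in $\mathcal B$ forever.

The corresponding solution has five walls. The moduli $|U_1|$ and $|U_2|$ are bounded
above and below, which gives the four distances. By Lemma \ref{block} (iii) and
\eqref{pert},
\[
\arg U_2(s)\ge\Big(\frac1{3\epsilon}-Ct_0^{-\eta}\Big)(s-s_0)-C .
\]
Since $\arg U_2=\varphi_2-\varphi_3+O(1)$, the bound on the relative phase follows. A
translation in time brings the initial time to $0$. This completes the proof of
Theorem \ref{th3}.

\appendix

\section{Estimates for the linearized operator}\label{AA}

\begin{proof}[Proof of Lemma \ref{lin}]
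By \eqref{defL}, $L=-D_x^2+B(x)$, with $B$ uniformly bounded. Moreover
$B\ge\kappa_1^2/2$ at distance more than some fixed $R$ from all the centers. Let
$\Sigma$ be the $R$-neighborhood of the centers. Then
\begin{equation}\label{garding}
\|v\|_{H^1}^2\le C\la Lv,v\ra+C'\|v\|_{L^2(\Sigma)}^2,\qquad
\|v\|_{H^2}\lesssim\|Lv\|+\|v\| .
\end{equation}

(i) Otherwise, there are parameters $p_n$ of a fixed type with $J(p_n)\to0$, and fields
$v_n\perp\cZ$ with $\|v_n\|_{H^2}=1$ and $\|Lv_n\|\to0$. After extraction, $M_{p_n}$ has
profiles $Q^i$ at points $x_n^i$, and $v_n(\cdot+x_n^i)$ converges weakly in $H^2$. The
limit lies in the kernel of $L_{Q^i}$. It is orthogonal to the parameter derivatives of
$Q^i$, because the corresponding fields $Z$ converge in $L^2$. By Lemma \ref{static}
(ii), it vanishes. Hence $\|v_n\|_{L^2(\Sigma)}\to0$, which contradicts \eqref{garding}.

(ii) The essential spectrum of $L$ lies in $[\kappa_1^2,\infty)$, so $\Pi_p$ has finite
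rank. Let $\Pi^0$ be the spectral projector on $(-c_0,c_0)$. By (i), its rank is at most
$\dim\cZ$. By \eqref{resid},
\[
\|Z-\Pi^0Z\|+\|L\Pi^0Z\|\lesssim J^{3/4}.
\]
Thus the range of $\Pi^0$ is $\Pi^0\cZ$, and the eigenvalues in $(-c_0,c_0)$ are
$O(J^{3/4})$. In particular $-c_0/2$ is never in the spectrum. This gives the continuity
of $\Pi_p$, nearby tangent bundles being identified by pointwise rotations. If
$v\perp\cZ$, then $\|\Pi^0v\|\lesssim J^{3/4}\|v\|$. If also $\Pi_pv=0$, we get
$\la Lv,v\ra\ge\frac12c_0\|v\|^2$, and we conclude by \eqref{garding}.

(iii) Otherwise, there are $J(p_n)\to0$ and $v_n$ with $\|v_n\|_{H^2}=1$ and
$Lv_n=-\lambda_nv_n$, where $c_0\le\lambda_n\le C$. The local limits of $v_n$ vanish,
since $L_{Q^i}\ge0$ for all the profiles. This contradicts \eqref{garding} again.
\end{proof}

\section{The Cauchy problem and the stationary solutions}\label{AB}

\begin{proof}[Proof of Proposition \ref{cauchy}]
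The local theory is standard. In the uniaxial case, see \cite[Theorem 4.1]{CI}. In
general, \eqref{llg} reads
\[
\partial_tm-(\alpha+\beta\,m\times)m''=O(|m'|^2+|m^\perp|).
\]
The matrix $\alpha+\beta\,m_0\times$ is continuous, has limits at $\pm\infty$, and has
the eigenvalues $\alpha$ and $\alpha\pm i\beta$. The operator with this coefficient is
therefore normally elliptic, and has maximal $L^2$ regularity \cite[Section 6.1]{PS}.
On a time interval of length $T$,
\[
\big\||m'|^2\big\|_{L^2_tL^2_x}\lesssim
T^{1/4}\|m'\|_{L^\infty_tL^2_x}^{3/2}\|m''\|_{L^2_tL^2_x}^{1/2}.
\]
The contraction argument for quasilinear parabolic equations \cite[Chapter 5]{PS} gives
local existence, uniqueness, continuous dependence, persistence of $H^2$ regularity and
smoothing. The lifespan is bounded from below in terms of $E(m_0)+\|m_0''\|$. The
function $n=|m|^2-1$ solves
$\partial_tn=\alpha n''+2\alpha(|m'|^2+\Lambda m\cdot m)n$, so it stays equal to $0$.
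Testing \eqref{llg} with $\tau$ gives $\dot E=-\alpha\delta^2$.

Next, $P_m\partial_t\tau=-L_m\partial_tm$, and $D_x$ commutes with $m\times$ on tangent
fields. By \eqref{defL} and \eqref{point},
\[
\frac d{dt}\delta^2\le-2\alpha\|D_x\tau\|^2+C(1+\|m'\|_{L^\infty}^2)\delta^2
\le C(1+\delta)\delta^2 .
\]
Since $\int\delta^2\,dt\le E_0/\alpha$, Gronwall's lemma gives
$\delta(t)\le C\delta(s)$ for $s\le t\le s+1$. Averaging in $s$, we obtain
\eqref{smooth}. Finally $\|m''\|\lesssim1+\delta$ by \eqref{point}, so the solution is
global.
\end{proof}

\begin{proof}[Proof of Lemma \ref{static}]
We begin with (iii), and check at the same time that the pairs are stationary.

\medskip

(iii) Put $S_a=\sech\xi_a$, $T_a=\tanh\xi_a$ and $D=\kappa_2-\kappa_1T_1T_2$. Let $F$ be
the denominator in \eqref{pair}, so that $1/F=S_1S_2/D$. Then
\[
\cP=D^{-1}\big(\kappa_0S_1T_2,\ \kappa_0S_2,\ \kappa_2T_1T_2-\kappa_1\big)
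\]
is a unit vector. Differentiating in $x$, we find
$F'=\kappa_0^2\cosh\xi_1\sinh\xi_2$, and
\[
\ell_{21}=\frac{\kappa_0^2}F,\qquad\ell_{23}=\frac{\kappa_0\kappa_2\sinh\xi_1}F,\qquad
\ell_{21}'=-\kappa_0^2\cP_1\cP_2,\qquad\ell_{23}'=-\kappa_2^2\cP_2\cP_3 .
\]
The last two relations mean that $\cP_2\tau_b=\cP_b\tau_2$ for $b=1,3$. Since $\cP_2>0$
and $\tau\perp\cP$, we get $\tau(\cP)=0$. Next, $\partial_{\xi_a}\cP=\cP_an_a$, where
\[
n_1=D^{-1}(\kappa_1T_2-\kappa_2T_1,\ \kappa_1S_1S_2,\ \kappa_0S_1),\qquad
n_2=D^{-1}(\kappa_2S_1S_2,\ \kappa_1T_1-\kappa_2T_2,\ \kappa_0T_1S_2)
\]
form an orthonormal tangent frame. The two derivatives are thus pointwise orthogonal.
The function
$(\cP\times\partial_{\xi_1}\cP)\cdot\partial_{\xi_2}\cP=\pm\cP_1\cP_2=\mp(1/F)'$ has
zero integral. We also have $\kappa_a\cP_a^2=(\partial_{\xi_a}\log F)'$, and
$\partial_{\xi_a}\log F\to\pm1$ as $x\to\pm\infty$. This gives the norms.

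By the formulas for $\ell_{21}$ and $\ell_{23}$, the vectors $Y_2$ and
$\kappa_2\cP_2n_2$ have the same first and third components. Both are tangent and
$\cP_2>0$, so they are equal. Then $Y_1=\cP'-Y_2=\kappa_1\partial_{\xi_1}\cP$. The fields
$\tau$ and $Y_a$ are equivariant under sign changes of the components.

\medskip

(i) The single walls are stationary by direct computation. Let $m\in\cE$ be stationary.
By \eqref{noether2}, $|m'|^2=\Lambda m\cdot m$. So $m_a''=(\kappa_a^2-u)m_a$ for
$a=1,2$, with $u=2\Lambda m\cdot m\in L^1$. As $m_a\in L^2$, it is a multiple of the Jost
solution at $-\infty$. In other words, $\psi_a=e^{-\kappa_ax}m_a$ has a limit $A_a$ at
$-\infty$, and
\[
\psi_a(x)=A_a-\int_{-\infty}^x\frac{1-e^{-2\kappa_a(x-s)}}{\kappa_a}
\Big(\sum_{b=1}^2\kappa_b^2e^{2\kappa_bs}\psi_b(s)^2\Big)\psi_a(s)\,ds .
\]
By Gronwall's lemma and ODE uniqueness, $m$ is determined by $m(-\infty)$ and
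$(A_1,A_2)$. For each value of $m(-\infty)$, the solutions in our list realize every
$(A_1,A_2)\neq0$ exactly once. In the uniaxial case,
$A_1+iA_2=2e^{i\varphi-\kappa z}$ for $W_{\varphi,o}(\cdot-z)$. In the biaxial case, the
walls give the four half-axes. The pairs give the four open quadrants, since
$|A_a|=2\kappa_0e^{-\kappa_az_a}/(\kappa_2-\kappa_1)$ for them.

\medskip

(ii) The potential of $L_Q$ is positive on some half-line $(-\infty,x_0]$. An element of
the kernel which vanishes at $x_0$ therefore vanishes on this half-line, and hence
everywhere. So the kernel has dimension at most $2$. This settles the case of the pairs
and of the walls \eqref{wall}, which have two independent parameter derivatives.

For a single wall in the plane $(e_a,e_3)$, put $b=3-a$. Splitting $v$ into its
components in this plane and along $e_b$, we find
\[
L_Q=(\mathcal H+\kappa_a^2)\oplus(\mathcal H+\kappa_b^2),\qquad
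\mathcal H=-\partial_x^2-2\kappa_a^2\sech^2\xi_a .
\]
The spectrum of the P\"oschl--Teller operator $\mathcal H$ consists of $[0,\infty)$ and
of the simple eigenvalue $-\kappa_a^2$. Hence the kernel of $L_Q$ is one-dimensional
when $\kappa_a\neq\kappa_b$, and $L_Q\ge0$ when $\kappa_a\le\kappa_b$.
\end{proof}

\end{document}
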